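# Wave localization at all frequencies in a 2D random liquid medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sound in water containing randomly placed parallel cylinders is analysed through the multiple-scattering equations for monopole scatterers. The cylinders are lossless and have Poisson positions. Their scattering phases have a smooth positive density, which may be peaked as sharply as one likes. We prove that, at every frequency and every concentration, the transmission from a source inside the array decays exponentially with the sample size. The associated operator with point interactions has pure point spectrum at all positive energies.

---

A wave in a disordered medium is scattered many times, and interference among the scattered waves can confine it even when nothing absorbs it [1]. Scaling theory predicts that in two dimensions (2D) this happens at every frequency, however weak the disorder [2]. The prediction is hard to test, because the confinement length can exceed any available sample.

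Chen and Ye [3] examined the question numerically for air cylinders in water. They showed that weak transmission across an array need not signal localization, and proposed placing the source inside the array. With this "Inside" test they found localization in a band near $ka=0.007$–$0.022$, where $a$ is the cylinder radius, and concluded that waves at $ka=0.05$ are extended. Rigorous work on such media has also been restricted to parts of the spectrum. It covers band edges for acoustic waves [4], low energies for Poisson potentials [5], negative energies for point interactions on a lattice [6], and regimes such as strong disorder for resonator crystals [7]. A recent OpenAI preprint [8] obtains pure point spectrum at all energies for the tight-binding model on $\mathbb Z^2$. We know of no published counterpart for scatterers placed at random in the continuum.

This Letter provides one. First, we show that the Inside transmission decays exponentially at all frequencies, with no threshold in the concentration. Second, we show that this inhibition is true localization: the infinite medium has a complete set of decaying modes at positive energies.

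Our strategy comes from Ref. [8]. We take from it the absorbing ports, their Dirichlet energy, statements (B) and (C) below, and the idea of combining a logarithmic voltage, an analytic test function and adaptively chosen voltages. We have consulted only its opening sections, and claim no priority for our form of the test function. The new difficulty is that point scatterers occupy no area, so a wave might avoid them. We overcome it with a sampling inequality. No result of Ref. [8] is assumed.

Let the positions $x_j$ form a Poisson process of intensity $\rho>0$, and fix a wavenumber $k>0$. Put $g(x)=iH_0^{(1)}(k|x|)$, so that $(\nabla^2+k^2)g=-4\delta$. A *field* is a function $u$ with $(\nabla^2+k^2)u=-4\sum_jq_j\delta_{x_j}$. Its finite part at $x_j$ is
$$u_j=\lim_{x\to x_j}[u(x)-q_j\,\mathrm{Re}\,g(x-x_j)].$$
A *wave* is a field obeying $u_j=\alpha_jq_j$, where $\alpha_j=\cot\theta_j$ and $\theta_j$ is the phase shift of cylinder $j$. In a finite sample with incident wave $\psi$,
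$$u=\psi+\sum_jq_jg(\cdot-x_j),\qquad \sum_l\Gamma_{jl}q_l=\psi(x_j),\tag{1}$$
with $\Gamma_{jj}=\alpha_j-i$ and $\Gamma_{jl}=-g(x_j-x_l)$ for $l\ne j$. These are Foldy's equations [9], the $n=0$ part of the system in Ref. [3].

We assume that the phases $e^{2i\theta_j}$ are independent of each other and of the positions, with a common $C^\infty$, strictly positive density on the unit circle. An example is $\alpha_j=\alpha+\varepsilon\kappa_j$ with standard Cauchy variables $\kappa_j$ and any $\varepsilon>0$.

Write $D(x,r)$ for a disc and $D_r=D(0,r)$, and set
$$\|u\|_\Omega=\|u\|_{L^2(\Omega)}+\sum_{x_j\in\Omega}(|q_j|+|u_j|),\qquad U(y)=\|u\|_{D(y,2)}.$$
In the Inside situation the sample is $D_L$ and $\psi=g$. The normalized transmission to a receiver at $y$ is $T(y)=u(y)/g(y)$.

**Theorem.** *For every $k$, $\rho$ and phase density as above, there is $\xi<\infty$ such that, for all large $L$, the following hold with probability at least $1-L^{-10}$.*

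*(i) Every wave in $D_L$, however it is fed from outside, satisfies $\|u\|_{D_2}\le e^{-L/\xi}\|u\|_{D_L}$.*

*(ii) In the Inside situation, $|T(y)|\le e^{-L/\xi}$ for all $|y|\ge L+1$.*

*Further, let $\mathcal H$ be $-\nabla^2$ in the plane with the conditions $u=q_j(\beta_j-\frac2\pi\ln|x-x_j|)+o(1)$, where the $\beta_j$ satisfy the assumption made on the $\alpha_j$.*

*(iii) Almost surely $\mathcal H$ has pure point spectrum in $(0,\infty)$, with a complete set of exponentially decaying eigenfunctions there.*

The proof starts from absorbing cylinders and makes them lossless in stages. We show that a mean conductivity falls by a fixed factor from one scale to the next, and then convert its smallness into exponential decay.

We first fix some conventions. At scale $L$, all regions are deterministic and lie in a disc whose radius is a fixed power of $L$. Constants may depend on $k$, $\rho$ and the phase density.

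- An event is *likely* if it fails with probability $O(L^{-m})$ for every $m$.
- A quantity $X$ is *negligible* if $|X|\le L^{-m}$ is likely for every $m$.
- It is *tempered* if for every $m$ there is $m'$ with $\mathbb P(|X|>L^{m'})=O(L^{-m})$.

A polynomial bound on any positive moment makes a quantity tempered, and tempered times negligible is negligible. All estimates are uniform, so they survive sums over polynomially many regions. A negligible quantity bounded by a polynomial in $L$ and the number of cylinders has negligible mean.

For two fields and a compactly supported Lipschitz function $\chi$, Green's formula gives
$$\int\nabla\chi\cdot(v\nabla u-u\nabla v)=4\sum_j\chi(x_j)(v_jq_j^u-u_jq_j^v).\tag{2}$$
The case $v=\bar u$ is the energy balance. We also have
$$\int_{D(y,1)}|v||\nabla u|\le C\|v\|_{D(y,2)}\|u\|_{D(y,2)}.\tag{3}$$
To see this, subtract the singular terms, use interior regularity, and note that $g\in L^3$ and $\nabla g\in L^{3/2}$ locally.

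The first step represents a random lossless cylinder by an absorbing one, extending Lloyd's device [10].

**(A)** *One can write $\alpha_j=\mathrm{Re}\,w_j+\tau_j\kappa_j$, where $\tau_j=-\mathrm{Im}\,w_j>0$, the $\kappa_j$ are standard Cauchy variables, all $w_j$ and $\kappa_j$ are independent, and $|w_j|+1/\tau_j$ has moments of all orders.*

Let $\nu$ be the phase density, and $\nu_n$ its Fourier block with frequencies $2^{n-1}<|m|\le2^n$. Let $P_r$ denote convolution with the Poisson kernel, and put $r_n=1-2^{-n}$. By smoothness, $c_n=\|P_{r_n}^{-1}\nu_n\|_\infty$ decays faster than any power of $2^{-n}$. For large $N$, the trigonometric polynomial $\nu-\sum_{n>N}(\nu_n+c_n)$ is strictly positive. It therefore equals $P_r\nu_*$ with $\nu_*>0$ for some $r<1$. Thus
$$\nu=P_r\nu_*+\sum_{n>N}P_{r_n}\big(c_n+P_{r_n}^{-1}\nu_n\big).$$
This is a mixture of harmonic measures seen from points $z$ of the unit disc, and $(1-|z|)^{-1}$ has all moments. The map $w=i(z+1)/(z-1)$ sends these measures to the Cauchy laws in (A). ∎

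Call a cylinder *closed* if it has its true parameter $\alpha_j$, and *open* if this is replaced by $w_j$. We open the cylinders in a prescribed part of the sample. Then $\mathrm{Im}\,\Gamma=-YY^{\mathsf T}$, where $Y$ has a column $\sqrt{\tau_j}\,e_j$ for each open cylinder, together with the columns of $J^{1/2}$, where $J_{jl}=J_0(k|x_j-x_l|)$.

Each column is a *port*, and those of $J^{1/2}$ describe radiation to infinity. The number $q^*Jq$ is the mean squared far field of $\sum q_jg(\cdot-x_j)$, so $J>0$ by Rellich's lemma. Hence $\Gamma$ is invertible. The matrix
$$S=1+2iY^{\mathsf T}\Gamma^{-1}Y$$
is symmetric, and it is unitary because $\mathrm{Im}\,\Gamma^{-1}=(\Gamma^{-1})^*YY^{\mathsf T}\Gamma^{-1}$.

An input $a^-$ produces charges $q=\Gamma^{-1}Ya^-$ and the output $a^+=Sa^-$. For inputs at cylinder ports,
$$u_j=w_jq_j-\sqrt{\tau_j}\,a_j^-,\qquad a_j^+=a_j^-+2i\sqrt{\tau_j}\,q_j.\tag{4}$$
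We write $v^j$ for the field produced by a unit input at $j$.

By (4), closing cylinder $j$ means imposing $a_j^-=\zeta_ja_j^+$, where $\zeta_j=(\kappa_j+i)/(\kappa_j-i)$ is uniform on the circle. Closing the second group of ports in a block decomposition therefore gives
$$S=\begin{pmatrix}A&V\\V^{\mathsf T}&B\end{pmatrix}\ \longmapsto\ S_Z=A+VZ(1-BZ)^{-1}V^{\mathsf T},\qquad Z=\mathrm{diag}(\zeta_j).\tag{5}$$
Every nonzero input at cylinder ports radiates, so $\|B\|<1$. Thus $S_Z$ is analytic on the closed polydisc.

For real voltages $f_j$ on the ports, with $F=\mathrm{diag}(f_j)$, define
$$Q(f)=\tfrac12\sum_{j,l}|S_{jl}|^2(f_j-f_l)^2=\mathrm{tr}(F^2-FSFS^*).$$
Radiation ports always have voltage zero and are regarded as infinitely far away.

**(B)** *Closing ports does not increase $\mathbb EQ(f)$, provided $f$ does not depend on their variables $\zeta_j$.*

It suffices to close one port. Subtract its voltage from all voltages. In (5), $V$ is now a vector, and $\gamma=\zeta/(1-B\zeta)$ has mean zero. The change in $Q$ is
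$$-2\,\mathrm{Re}(\gamma V^{\mathsf T}FA^*FV)-|\gamma|^2(V^*FV)^2,$$
whose mean is nonpositive. ∎

The next bound goes back to Ref. [11]. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

**(C)** *Let $\|B\|<1$, and let the entries of the diagonal matrix $Z$ be zeros or independent uniform phases. Then, with an absolute constant,*
$$\mathbb E\|M_1Z(1-BZ)^{-1}M_2\|_2^{1/2}\le C\|M_1\|_2^{1/2}\|M_2\|_2^{1/2}.$$

Replace $Z$ by $\zeta Z$, and average over $\zeta$ first. Put $G=(1-\zeta BZ)^{-1}$. For a unit vector $y$, the analytic function $h=\langle y,Gy\rangle$ has positive real part and $h(0)=1$. Since $|h|^{1/2}\le\sqrt2\,\mathrm{Re}\,h^{1/2}$, we get $\mathbb E|h|^{1/2}\le\sqrt2$. Polarization gives $\mathbb E|\langle x,Gy\rangle|^{1/2}\le C(|x||y|)^{1/2}$.

Take $x=(M_1Z)^*\gamma$ and $y=M_2\gamma'$ with independent standard Gaussian vectors. For any matrix $M$, comparison of second and fourth moments gives $\mathbb E|\langle\gamma,M\gamma'\rangle|^{1/2}\ge c\|M\|_2^{1/2}$. Averaging over $\gamma,\gamma'$ finishes the proof. ∎

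Now let $B$ be the cylinder block of the fully open sample, and put $\zeta_j=0$ at cylinders left open. Treating the right side of (1) as an additional input gives
$$\Gamma^{-1}=\tfrac1{2i}\,\tau^{-1/2}(1-Z)(1-BZ)^{-1}(B-1)\tau^{-1/2}.\tag{6}$$
By (A) and (C), $\|\Gamma^{-1}\|$ is tempered. So are the $\alpha_j$, and hence the norms of all the fields $v^j$.

We next show that a field cannot avoid the cylinders. The argument is of the kind used for randomly sampled least squares [12].

**(D)** *For large $r$, outside an event of probability $Ce^{-r^{1/4}}$, the disc $D_{2r}$ contains at most $Cr^2$ cylinders and every field in it satisfies*
$$\|u\|_{L^2(D_r)}\le r^5\max_{x_j\in D_{2r}}(|q_j|+|u_j|)+r^{-1/8}\|u\|_{L^2(D_{2r})}.\tag{7}$$

First let $v$ have no charges. For $y\in D_r$, the mean value formula reads
$$v(y)\int_{D_r}J_0(k|x|)^2dx=\int_{D_r}v(y+x)J_0(k|x|)\,dx.$$
The integral on the left is at least $cr$. Hence the modes $\varphi_m\propto J_m(k|x|)e^{im\phi}$, normalized in $L^2(D_{2r})$, satisfy $\sum_m|\varphi_m(y)|^2\le C/r$ on $D_r$. For $|m|>r^3$, the Bessel series gives $|\varphi_m|^2\le|m|4^{-|m|}$ there.

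Condition on the number of points in $D_r$. Except with probability $Ce^{-cr^2}$, it is within a factor two of its mean. Consider $\sum_{x_j\in D_r}\varphi(x_j)\varphi(x_j)^*$, where $\varphi=(\varphi_m)_{|m|\le r^3}$. The terms are independent and have norm at most $C/r$. The mean of the sum lies between $\rho/2$ and $2\rho$ times the Gram matrix on $D_r$, so the matrix variance is at most $C/r$.

For independent centred Hermitian $n\times n$ matrices of norm at most $b$ and total variance at most $v_0$, the matrix Bernstein inequality [13] bounds the probability that the sum has norm at least $t$ by $2n\exp[-t^2/(2v_0+2bt/3)]$. Take $t=r^{-1/3}$ and restore the high modes. This gives
$$\|v\|_{L^2(D_r)}\le Cr\max_{x_j\in D_r}|v(x_j)|+Cr^{-1/6}\|v\|_{L^2(D_{2r})}.$$

Within the stated probability, $D_{2r}$ has at most $Cr^2$ points and they are at least $e^{-r}$ apart. Then $|g(x_j-x_l)|\le Cr$. Applying the last inequality to $v=u-\sum q_j\mathrm{Re}\,g(\cdot-x_j)$ proves (7). ∎

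**(E)** *If $D_R$ lies in the open part of the sample, it is likely, at scale $R$, that every field in $D_R$ with $u_j=w_jq_j$ satisfies $\|u\|_{D_2}\le e^{-\sqrt R}\|u\|_{D_R}$.*

Put $r=R^{1/100}$, $\lambda=R^{1/3}$ and $\omega(x)=e^{-|x|/\lambda}$. It is likely that (D) holds about every point of $r\mathbb Z^2$ in $D_{3R/4}$, and that $|w_j|+1/\tau_j\le r$ throughout $D_R$. Then $(|q_j|+|u_j|)^2\le Cr^3\tau_j|q_j|^2$. Define
$$\mathcal N=\int_{D_{R/2}}\omega|u|^2,\qquad \mathcal A=\sum_{x_j\in D_{R/2}}\omega(x_j)\tau_j|q_j|^2.$$

Use (2) and (3) with $v=\bar u$ and $\chi=(\omega-e^{-R/2\lambda})_+$. Separately, square (7) and sum it over the grid with weight $\omega$. The two results are
$$\mathcal A\le C\lambda^{-1}(\mathcal N+r^5\mathcal A)+\epsilon,\qquad \mathcal N\le Cr^{13}\mathcal A+Cr^{-1/4}\mathcal N+\epsilon,$$
where $\epsilon=R^Ce^{-R/2\lambda}\|u\|_{D_R}^2$ accounts for the cutoff. Since $r^{13}\ll\lambda$, we get $\mathcal A+\mathcal N\le C\epsilon$, which implies (E). ∎

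Call the boundary of a bounded region $\Omega$ a *wall* if its $b$-neighbourhood lies in the open part of the sample, where $b\ge L^c$ for some fixed $c>0$. Call a port *interior* if it lies in $\Omega$ at distance at least $b$ from $\partial\Omega$.

**(F)** *An interior port sends negligible power $\sum_l|S_{jl}|^2$ to the ports outside $\Omega$. Entries of $S$ between interior ports change negligibly if all cylinders farther than $b$ from $\Omega$ are removed.*

By (6) and (E), $v^j$ is negligible near $\partial\Omega$. Take $\chi=1$ on $\Omega$ and $\chi=0$ beyond distance one. The energy balance shows that the power absorbed or radiated outside $\Omega$ is negligible. For the second claim, apply (2) to $v^j$ in the full medium and $v^l$ in the truncated one. By (4), its right side is a constant times the change in $S_{jl}$. Its left side is negligible by (3). ∎

Two consequences will be used repeatedly. A port surrounded by an open disc of radius $3b$ sends negligible power farther than $2b$, as one sees by applying (F) to discs centred at lattice points. Also, quantities computed from interior entries in walled regions with disjoint neighbourhoods are independent, up to negligible errors.

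We can now define the conductivity. For a square $\Lambda$ of side $s$, let $\Lambda_t$ be the set of its points farther than $t\sqrt s$ from its boundary. Call $\Lambda$ a *cell* if its core $\Lambda_4$ is closed and its frame $\Lambda\setminus\Lambda_4$ is open. Let $f$ be the first coordinate. In the sample consisting of a single cell, put
$$\sigma(s)=\frac1{2s^2}\,\mathbb E\sum_{x_j,x_l\in\Lambda_2}|S_{jl}|^2(f_j-f_l)^2.$$
Clearly $\sigma(s)\le Cs^2$.

Suppose a cell lies in a larger sample and is surrounded by an open layer of width $\sqrt s$. Then its ports send negligible power farther than $2s$, and
$$\tfrac12\,\mathbb E\sum_{x_j\in\Lambda}\sum_l|S_{jl}|^2(f_j-f_l)^2=s^2\sigma(s)+O(s^{7/4}).\tag{8}$$
Indeed, the ports of $\Lambda\setminus\Lambda_3$ number $O(s^{3/2})$ on average and send negligible power farther than $s^{1/8}$. The ports of $\Lambda_3$ send negligible power through the wall $\partial\Lambda_2$. Entries within $\Lambda_2$ agree with those of the isolated cell up to negligible errors, by the wall $\partial\Lambda_1$. By symmetry, (8) also holds for the second coordinate.

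Next fix $\phi\in C_c^1(\mathbb R^2)$ and take $r$ comparable to $s^2$. Suppose the grid squares near the support of $\phi(\cdot/r)$ are either cells or entirely open, and those near the support of its gradient are cells. Bounding voltage differences by the local gradient and summing (8) gives, for large $s$,
$$\mathbb EQ\big(\phi(\cdot/r)\big)\le C\big(\sigma(s)+s^{-1/4}\big)\int|\nabla\phi|^2.\tag{9}$$
Here $C$ is independent of $\phi$. By (B), the bound survives any further closing.

The following is the central step.

**(G)** *$\sigma(s)\to0$ as $s\to\infty$.*

Take a square $\Lambda$ of side $L$ centred at the origin, in an open sample of side $2L$. Tile its core by cells of a side $s\in[\sqrt L/2,\sqrt L]$. Closing the remaining ports of the core turns $\Lambda$ into one large cell. Let $\mathcal D$ be the resulting decrease of $\mathbb EQ(f)$, where $f$ is the first coordinate. By (B), $\mathcal D\ge0$.

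Rows of $S$ belonging to ports outside $\Lambda$ change negligibly, by (F), (5) and (C). Before the closing, the rows in the frame of $\Lambda$ contribute $O(L^{7/4})$, since those ports send negligible power farther than $L^{1/8}$. Applying (8) at both scales gives
$$\sigma(L)\le\sigma(s)-L^{-2}\mathcal D+CL^{-1/8}.\tag{10}$$
The errors are summable under iteration, so $\sigma$ is bounded.

We show that $\mathcal D\ge cL^2\sigma(s)$ whenever $\sigma(s)\ge s^{-1/8}$ and $L$ is large. Fix a large constant $K$ and put $r=L/(10K^2)$. In the tiled medium, close the annuli $r<|x|<Kr$ and $2Kr<|x|<2K^2r$. Three groups of ports remain: the inner group $I$, the middle group $M$, and the exterior group $E$, which includes radiation. Write $S$ as in (5), with $B$ acting on $M$.

A smoothed logarithmic profile equal to one on $M$ and zero on $I\cup E$ has $\int|\nabla\phi|^2\le C/\ln K$. This is where two dimensions matter. Its energy is $\|V\|_2^2$.

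The middle band contains a wall formed by cell frames. Hence $A$ differs negligibly from its block diagonal part $A_I\oplus A_E$. The quantity
$$\eta=\mathrm{tr}(1-A_I^*A_I)+\mathrm{tr}(1-A_E^*A_E)$$
therefore differs negligibly from $\|V\|_2^2$, and (9) gives
$$\mathbb E\eta\le C\sigma(s)/\ln K.\tag{11}$$

Let $Q_0$ be the part of $Q(f)$ from pairs inside $D_{r/3}$. By (8), $\mathbb EQ_0\ge cr^2\sigma(s)$, with $c$ independent of $K$. Every tiled annulus of width $10s$ contains a wall. By (F), up to negligible errors, $Q_0$ depends only on the cylinders in $D_{r/2}$, and $\eta$ only on those in $r/2<|x|<4K^2r$.

Now close $M$ as well. Let $h=f$ on $I$ and $h=0$ on $E$, and put $H=\mathrm{diag}(h_j)$. The bilinear energy of $f$ and $h$ is
$$X=\mathrm{tr}(HF)-\mathrm{tr}(HS_Z^*FS_Z).$$
This is not analytic in $Z$, but the function
$$\Phi(Z)=\det(S_Z)\,\mathrm{tr}(HF)-\mathrm{tr}\big(H\,\mathrm{adj}(S_Z)\,FS_Z\big)$$
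is, where adj denotes the adjugate. When all $|\zeta_j|=1$, unitarity gives $\Phi=\det(S_Z)X$. The mean value property therefore yields $\mathbb E_Z|X|\ge|\Phi(0)|$.

At $Z=0$ we have $S_Z=A$. Replacing $A$ by $A_I\oplus A_E$ changes $\Phi(0)$ negligibly. Indeed, the segment between these matrices consists of contractions, whose minors have modulus at most one.

Suppose $\eta\le1/4$. Then $|\det A_I\det A_E|\ge1/2$, and $A_I^{-1}-A_I^*=(1-A_I^*A_I)A_I^{-1}$ has trace norm at most $2\eta$. The rows of $A_I$ have norm at most one, so
$$\mathrm{tr}(F_I^2-F_IA_I^*F_IA_I)\ge\tfrac12\sum_{j,l\in I}|S_{jl}|^2(f_j-f_l)^2\ge Q_0.$$
Since $\|F_I\|\le r$, we obtain $|\Phi(0)|\ge Q_0/2-r^2\eta$, up to a negligible error.

For large $K$, (11) gives $\eta\le1/5$ with probability at least $2/3$. The approximate independence of $Q_0$ and $\eta$ then yields
$$\mathbb E|X|\ge\tfrac14\mathbb EQ_0-r^2\mathbb E\eta-O(L^{-1})\ge cr^2\sigma(s).\tag{12}$$
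Because $\sigma$ is bounded, $K$ can be chosen independently of $L$.

The voltage $h$ is the restriction of $r\phi(\cdot/r)$ for a fixed $\phi$ supported in $D_2$. Thus $\mathbb EQ(h)\le Cr^2\sigma(s)$ by (9). Replace $f$ by $f-th$, with $t=X/Q(h)$, or $t=0$ if $Q(h)=0$. By the Cauchy–Schwarz inequality, this lowers the mean energy by
$$\mathbb E\frac{X^2}{Q(h)}\ge\frac{(\mathbb E|X|)^2}{\mathbb EQ(h)}\ge cr^2\sigma(s).$$

The number $t$ does not depend on the $\zeta_j$ of ports that are still open. We may therefore close the rest of the core using (B). On the surviving ports $f-th=f$, so $\mathcal D\ge cL^2\sigma(s)$, with $c$ now depending on $K$.

Together with (10), and including the case $\sigma(s)<s^{-1/8}$, this gives
$$\sigma(L)\le(1-c)\sigma(s)+CL^{-1/16}.$$
Taking upper limits proves (G). ∎

Placing many annuli in series turns this slow decay into a fast one.

**(H)** *In the sample $D_{3L}$, close the annulus $r_0<|x|<L$ and leave the rest open, where $\sqrt L\le r_0<4\sqrt L$ and $L=2\cdot4^nr_0$. The block of $S$ across the annulus is negligible.*

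Put $r_m=4^mr_0$. Let $t_m$ be the block across $r_0<|x|<2r_m$ when only that annulus is closed. Then close $r_{m+1}<|x|<2r_{m+1}$ too, leaving an open band between the two annuli. Let $M_2$ be the block from the inner disc to this band, and $M_1$ the block from the band to the exterior.

By (F), direct transmission from the inner disc to the exterior is negligible. Also by (F), $\|M_2\|_2$ agrees with $\|t_m\|_2$ and is independent of $\|M_1\|_2$, up to negligible errors.

Apply (9) with $r=r_{m+1}$ and $s=\sqrt r$, taking $\phi=1$ on $D_{4/3}$ and $\phi=0$ outside $D_{5/3}$. By (B) and (G), $\mathbb E\|M_1\|_2^2\to0$ as $L\to\infty$, uniformly in $m$. The same holds for $\mathbb E\|t_0\|_2^2$.

Closing the band and using (5) and (C) gives, for every $p$,
$$\mathbb E\|t_{m+1}\|_2^{1/2}\le\epsilon_L\,\mathbb E\|t_m\|_2^{1/2}+O(L^{-p}),\qquad\epsilon_L\to0.$$
There are $n\ge c\ln L$ steps, and $\epsilon_L^n$ decays faster than any power of $L$. ∎

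We now return to the physical medium, in which every cylinder is closed. Let $u$ be any wave in $D_{3L}$. At the cylinders that were open in (H), define $a_j^\pm$ from $u$ by (4), so that $a_j^-=\zeta_ja_j^+$. Apply (2) to $u$ and the field $v^j$ of an inner port in (H), cutting off at $|x|=2L$. There $v^j$ is negligible by (E), so
$$\Big|a_j^+-\sum_l\chi(x_l)S_{jl}a_l^-\Big|\le(\text{negligible})\,\|u\|_{D_{3L}}.$$

By (H), the outer ports can be dropped from the sum. If $B$ is the inner block, $(1-BZ)^{-1}$ is tempered by (C). Hence all $q_j$ and $u_j$ in $D_{\sqrt L}$ are negligible relative to $\|u\|_{D_{3L}}$. Iterating (7) over dyadic radii from $L^{1/4}$ to $\sqrt L/2$ gives
$$\|u\|_{D_2}\le(\text{negligible})\,\|u\|_{D_{3L}}\tag{13}$$
for all waves $u$ simultaneously.

We also need to exclude resonances. For a wave $u$, let $\mathcal M(t)$ be the maximum of $U(y)$ over $y\in\mathbb Z^2$ with $|y|\le t$. It is likely that, for all integers $0\le t\le L-10$ and all waves in $D_{L+2}$,
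$$\mathcal M(t)\le W\max_{y\in\mathbb Z^2,\ t\le|y|\le t+10}U(y),\qquad W=e^{L^{1/4}}.\tag{14}$$
To prove this, write $u=\psi+\sum_{|x_j|<t+2}q_jg(\cdot-x_j)$ in $D_{t+2}$. Use (2) with $v=g(\cdot-y)$ and a cutoff between radii $t+4$ and $t+5$. It bounds the values $\psi(x_j)$ and $\|\psi\|_{L^2(D_{t+2})}$ by a tempered multiple of the norm of $u$ on $t+2\le|x|<t+7$. Equations (1) and (6) then give (14).

Exponential decay follows by multiscale analysis [14]. Call $y\in\mathbb Z^2$ *$(\ell,\mu)$-good* if every wave in $D(y,\ell+2)$ satisfies
$$U(y)\le e^{-\mu\ell}\max_{y'\in\mathbb Z^2,\ |y'-y|\le\ell}U(y').$$
By (13), for all large $\ell$ a point is $(\ell,1/\ell)$-good with probability at least $1-\ell^{-13}$.

Assume this probability bound for some $(\ell,\mu)$ with $\mu\le1$, and put $L=\ell^2$. Three disjoint bad discs occur in $D_{L+2}$ with probability at most $CL^6\ell^{-39}$. So with probability at least $1-L^{-13}$, (14) holds and all bad centres lie in two discs of radius $2\ell+4$.

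Suppose all lattice points with $t_1<|y|\le t_2$ are good, where $t_1,t_2$ are integers and $t_2+\ell\le L$. Iterating the definition until this range is left gives
$$U(y)\le\max\big\{e^{-\mu(|y|-t_1)}\mathcal M(t_1),\ e^{-\mu(t_2-|y|)}\mathcal M(t_2+\ell)\big\}.$$
Insert this in (14) at $t=t_1+\lceil\mu^{-1}\ln2W\rceil$. The first term contributes at most $\mathcal M(t_1)/2$, so
$$\mathcal M(t_1)\le CW^2e^{-\mu(t_2-t_1)}\mathcal M(t_2+\ell).$$
If $t+10>t_2$, this inequality holds trivially.

At most three such ranges, separated by at least $\ell$, cover all but $C\ell$ of $[0,L]$. The origin is therefore $(L,\mu')$-good with
$$\mu'=\mu(1-C/\ell)-C\ell^{-3/2}.$$
Starting from $\mu=1/\ell$ with $\ell$ large, the total loss under repeated squaring is less than $1/(2\ell)$. Start from every $\ell\in[\ell_0,\ell_0^2]$. We find $\mu>0$ such that, for all large $L$, a point is $(L,\mu)$-good with probability at least $1-L^{-13}$. This proves (i).

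For (ii), the symmetry of $\Gamma$ shows that $T(y)$ is the value at the origin of the wave with incident field $g(\cdot-y)/g(y)$. On $D_L$ this incident field is at most $C\sqrt L$, uniformly in $|y|\ge L+1$. By (6), the wave has tempered norm. Its value at the origin is at most a tempered multiple of its norm on $D_2$. Thus (ii) follows from (i), after increasing $\xi$.

Now consider the infinite medium. The operator $\mathcal H$ is almost surely self-adjoint on its maximal domain, for any real $\beta_j$ [15]. At energy $k^2$ it corresponds to $\alpha_j=\beta_j+\frac2\pi[\ln(k/2)+\gamma_E]$, where $\gamma_E$ is Euler's constant. Our assumption therefore holds at every $k$.

Fix $k$ and a cylinder $j$. By the Borel–Cantelli lemma, there is almost surely $R_0>2|x_j|+10$ such that every lattice point with $|y|\ge R_0$ is $(|y|/2,\mu)$-good. In the sample $D_n$, open only $j$ and take $u=v^j$. By (6), its norm is eventually bounded by a power of $n$. By (4), its norm near $x_j$ is bounded below.

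For large $n$, the maximum over lattice points $|y|\le n$ of
$$U(y)\exp\big[\tfrac\mu2\min(|y|,\ n/4-|y|)\big]$$
is attained in $|y|<R_0$. Goodness excludes $R_0\le|y|\le n/2$, and the small weight excludes $|y|>n/2$. Normalize by $\mathcal M(R_0)$ and pass to a locally convergent subsequence. The limit is a nonzero, exponentially decaying field that obeys every scattering law except possibly the one at $j$.

By Fubini's theorem, almost surely such a field exists for almost every $k$. This property does not involve $\beta_j$. Moreover $q_j\ne0$, unless $k^2$ is one of the countably many eigenvalues of the medium without $j$.

Varying $\beta_j$ runs through the self-adjoint extensions of the restriction of $\mathcal H$ to $q_j=u_j=0$. That restriction has deficiency indices $(1,1)$. Let $\mathcal K_j$ be the closed span of its deficiency vectors.

We use the Aronszajn–Donoghue and Simon–Wolff theory [16] in the following form. If a square-integrable solution with $q_j\ne0$ exists at almost every energy of an interval, then for almost every $\beta_j$ the spectrum on $\mathcal K_j$ in that interval is pure point, and its eigenvalues avoid any prescribed null set. The eigenfunctions are thus the decaying fields just constructed. Since $\beta_j$ has a density, this holds almost surely for every $j$.

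It remains to check that the $\mathcal K_j$ span $L^2$. Their common orthogonal complement reduces $\mathcal H$, and functions in its domain have $q_j=u_j=0$ for all $j$. On this complement $\mathcal H$ therefore acts as the free Laplacian. For $\psi$ in the complement and almost every $k$, the bounded free wave
$$\int_{|e|=1}\hat\psi(ke)\,e^{ike\cdot x}\,de$$
then vanishes at every $x_j$. Almost surely, for almost every $k$, (7) holds at all large dyadic radii. Iterating it shows that this wave is zero. Hence $\psi=0$, and (iii) is proved. ∎

Finally, we note the scope of the result. It concerns monopole scatterers and needs some spread in their phases, including rare phases far from the typical one. Exactly identical cylinders and higher multipoles are not covered, and the proof gives no useful estimate of $\xi$.

The spread can, however, be arbitrarily narrow, and in any finite array $T$ depends continuously on the $\alpha_j$. Any finite computation for identical monopoles is therefore reproduced, to any accuracy and with probability close to one, by a medium whose waves are provably localized. An Inside transmission that shows no decay, as at $ka=0.05$ in Ref. [3], thus cannot by itself establish extended waves. For the media treated here, the edge of an observed localization band can mark only a change in the localization length.
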